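# A set with no Schauder basis of exponentials

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a compact set $S\subset\mathbb R$, consisting of a sequence of intervals and one limit point, such that $L^2(S)$ has no Schauder basis of exponentials with real frequencies. In fact no such exponential system is both complete and uniformly minimal in $L^p(S)$, for any $1\le p\le2$. In every dimension $d\ge2$ the same holds for a domain obtained from the cube by an arbitrarily small continuous deformation of one face. The proof rests on a form of Landau's density inequality with a remainder term. We also determine how closely a uniformly minimal system with a given constant can approach the critical density in the worst case, up to a constant factor for integer frequencies and up to a logarithm for real ones.

## 1. Introduction

Write $e_\lambda(t)=e^{2\pi i\lambda\cdot t}$ and $\mathcal E(\Lambda)=\{e_\lambda\}_{\lambda\in\Lambda}$ for $\Lambda\subset\mathbb R^d$. We answer the following question in the negative.

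> Does $L^2(S)$ have a Schauder basis of exponentials for every bounded set $S\subset\mathbb R^d$ of positive measure?

That is, can one always find a sequence $(\lambda_n)$ such that every $f\in L^2(S)$ has a unique norm-convergent expansion $\sum c_ne_{\lambda_n}$?

### Previous results

The known obstructions in $L^2$ concern Riesz bases, for which the expansions converge unconditionally.

- Every finite union of intervals has a Riesz basis of exponentials (Kozma and Nitzan [KN]). Kozma, Nitzan and Olevskii [KNO] constructed a bounded subset of $\mathbb R$ that has none.
- Ortega-Cerdà [OC] proved that balls in dimension $d\ge2$ and triangles have no such Riesz basis. See also Wan [W] and Lee [Le]. On the other hand, every bounded convex domain has a complete and minimal exponential system [OC].
- Enstad and van Velthoven [EV] showed that a Riesz sequence at the critical density yields a Riesz basis as a weak limit of translates. Riesz sequences near the critical density always exist; see Bownik and van Velthoven [BV].

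For $p\ne2$, Lev and Tselishchev [LT] ruled out unconditional expansions in exponentials in $L^p$.

Conditional bases form a strictly larger class. Semenov [Se] constructed an exponential Schauder basis on an interval that is not a Riesz basis, and he points out that the nonexistence theorems of [OC] do not rule out Schauder bases. Freeman, Liehr and Taylor [FLT] constructed a Schauder basis of translates in $L^2(\mathbb R)$. This gives a *weighted* $L^2$ space with an exponential Schauder basis and no exponential Riesz basis. To my knowledge, no set $S$ was previously known for which $L^2(S)$ has no exponential Schauder basis.

### New results

A system in a normed space is *uniformly minimal* if the distances from each of its vectors to the span of the others are bounded below by a positive constant. A Schauder basis whose vectors have equal norms is complete and uniformly minimal, because its coefficient functionals are uniformly bounded.

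We call $\Lambda$ **$M$-minimal on $S$** if these distances for $\mathcal E(\Lambda)$ in $L^2(S)$ are all at least $1/M$. Equivalently, there are $h_\lambda\in L^2(S)$ with
$$
\int_S e_\mu\overline{h_\lambda}=\delta_{\lambda\mu},\qquad \|h_\lambda\|_{L^2(S)}\le M\qquad(\lambda,\mu\in\Lambda).\tag{1}
$$
With $Q$ ranging over axis-parallel cubes of side $R$, put
$$
D^+(\Lambda)=\limsup_{R\to\infty}\sup_Q\frac{\#(\Lambda\cap Q)}{R^d},\qquad
D^-(\Lambda)=\liminf_{R\to\infty}\inf_Q\frac{\#(\Lambda\cap Q)}{R^d}.
$$
Landau [La] proved $D^+(\Lambda)\le|S|$ for Riesz sequences. Olevskii and Ulanovskii proved the same bound under (1) for compact $S$, together with a sharp version for approximate biorthogonality; see [OU]. Nitzan and Olevskii [NO] treated general sets, and [N] contains further extensions.

**Theorem 1.** *There is a set $S$ of each of the following kinds.*

*(A) A compact subset of $[0,1]$ consisting of $0$ and a sequence of disjoint closed intervals tending to $0$.*

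*(B) For any $d\ge2$ and $\varepsilon>0$, a domain*
$$
\{t\in(0,1)^{d-1}\times\mathbb R:\ 0<t_d<1+\psi(t_1)\},
$$
*where $\psi:[0,1]\to[0,\varepsilon]$ is continuous.*

*In both cases $S$ has the following properties.*

*(i) For every $M$ there is $\gamma>0$ such that $D^+(\Lambda)\le|S|-\gamma$ whenever $\Lambda$ is $M$-minimal on $S$.*

*(ii) For $1\le p\le2$, no system $\mathcal E(\Lambda)$ is both complete and uniformly minimal in $L^p(S)$. In particular, $L^p(S)$ has no Schauder basis of exponentials, in any ordering.*

The main tool is the following inequality. We write $P_c=\sum c_\lambda e_\lambda$ for finitely supported $c$. We say that $\Lambda$ has *Bessel bound $B$ on $\Omega$* if $\int_\Omega|P_c|^2\le B\sum|c_\lambda|^2$ for all such $c$. All sets are measurable, and disjointness in Theorem 2 and Proposition 6 is understood up to null sets.

**Theorem 2.** *Let $S,\Omega\subset\mathbb R^d$ be bounded. Let $\Lambda$ be $M$-minimal on $S$, with Bessel bound $B$ on $\Omega$, and put $D=D^+(\Lambda)$. Let $E_1,E_2,\dots$ be disjoint subsets of $S$. For each $i$, let $H_i\subset\mathbb R^d$ be a set of $m_i\ge1$ vectors such that the translates $E_i+\eta$, $\eta\in H_i$, are disjoint and contained in $\Omega$. Put $K_i=(S\setminus E_i)+H_i$. Then $D\le|S|$ and*
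$$
\sum_i m_i\,\bigl(D-|K_i|\bigr)_+\ \le\ BM^2D.\tag{2}
$$

Equality holds in (2) for $S=E_1=[0,1/m)$, $\Omega=[0,1)$, $H_1=\{j/m:0\le j<m\}$ and $\Lambda=m\mathbb Z$, with $B=1$ and $M^2=m$.

Our last result gives the worst-case size of the density gap.

**Theorem 3.** *Let $M\ge1$.*

*(a) Every $S\subset[0,1]$ admits an $M$-minimal set $\Lambda\subset\mathbb Z$ with $D^+(\Lambda)\ge|S|-M^{-2}$.*

*(b) There is a finite union of intervals $S\subset[0,1]$, $|S|>1/2$, on which every $M$-minimal $\Lambda\subset\mathbb Z$ satisfies $D^+(\Lambda)\le|S|-\dfrac1{72M^2}$.*

*(c) There is a finite union of intervals $S\subset[0,1]$, $|S|>1/2$, on which every $M$-minimal $\Lambda\subset\mathbb R$ satisfies $D^+(\Lambda)\le|S|-\dfrac{c}{M^2(1+\log M)}$. Here $c>0$ is absolute.*

### Method

The starting point is the idea of Olevskii and Ulanovskii [OU]. Information about individual delta functions, such as (1), gives no control of the smallest singular value of the system. It does give a Hilbert–Schmidt bound, and such a bound is enough for Landau's dimension count.

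We localize this Hilbert–Schmidt bound to pieces of $S$. We combine it with comb-shaped sets and the translation technique, both taken from [KNO]. In [KNO] one badly conditioned vector contradicts the Riesz property. That cannot suffice here, since conditional bases have such vectors.

Instead, we show that each comb produces a badly conditioned subspace of proportional dimension. At the critical density, a fine comb spread over an interval of length $a$ must then carry, on average, at least a constant times $a$ of the energy $\|h_\lambda\|^2$, however small its measure is. We superpose combs with $\sum a_i=\infty$.

## 2. Preliminaries

If $S$ is bounded and $\Lambda$ is $M$-minimal on $S$, then distinct $\lambda,\mu\in\Lambda$ satisfy
$$
M^{-1}\le\|e_\lambda-e_\mu\|_{L^2(S)}\le2\pi|\lambda-\mu|\,|S|^{1/2}\sup_{t\in S}|t|.
$$
Thus $\Lambda$ is separated, and $D^+(\Lambda)<\infty$.

We use the classical Plancherel–Pólya inequality: a separated set has a finite Bessel bound on any bounded $\Omega$, depending only on $\Omega$ and the separation constant (see, for example, [KNO, §2]). Everything else is proved below.

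The first lemma is Landau's dimension count in Hilbert–Schmidt form.

**Lemma 4.** *Let $K\subset\mathbb R^d$ be bounded and let $\varepsilon>0$. For all large $R$, every cube $Q$ of side $R$, and every finite $\Gamma\subset Q$, there is a subspace $W\subset\mathbb C^\Gamma$ of codimension at most $(|K|+\varepsilon)R^d$ such that any orthonormal basis $(c^\nu)$ of $W$ satisfies*
$$
\sum_\nu\int_K|P_{c^\nu}|^2\le\varepsilon\,\#\Gamma .
$$

*Proof.* Choose a finite union $K'$ of non-overlapping cubes $J$, with a common side $s$, such that $|K\triangle K'|<\varepsilon/2$. The functions $s^{-d/2}\mathbf 1_Je_k$, $k\in s^{-1}\mathbb Z^d$, form an orthonormal basis of $L^2(K')$. Direct integration gives
$$
\bigl|\langle e_\lambda,s^{-d/2}\mathbf 1_Je_k\rangle\bigr|^2\le C_{s,d}\prod_{l=1}^d(1+|\lambda_l-k_l|)^{-2}.
$$
Let $Y$ be the span of the basis functions with $\operatorname{dist}(k,Q)\le r$, and let $\pi$ be the orthogonal projection of $L^2(K')$ onto $Y$. By the last estimate we can fix $r$, independently of $Q$, so that
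$$
\|e_\lambda-\pi e_\lambda\|_{L^2(K')}^2\le\varepsilon/2\qquad(\lambda\in Q).
$$
For large $R$ we have $\dim Y=(|K'|+o(1))R^d\le(|K|+\varepsilon)R^d$. Put $W=\{c:\pi P_c=0\}$. Its codimension is at most $\dim Y$.

Extend $\pi e_\lambda$ by zero outside $K'$ and put $u_\lambda=e_\lambda-\pi e_\lambda$. Then $\|u_\lambda\|^2_{L^2(K)}\le\varepsilon$. Hence the operator $c\mapsto\sum c_\lambda u_\lambda$ from $\mathbb C^\Gamma$ to $L^2(K)$ has squared Hilbert–Schmidt norm at most $\varepsilon\,\#\Gamma$. On $W$ it coincides with $c\mapsto P_c$, and restriction to a subspace does not increase the Hilbert–Schmidt norm. ∎

## 3. Proof of Theorem 2

Choose cubes $Q_n$ of side $R_n\to\infty$ such that $\Gamma_n=\Lambda\cap Q_n$ has $N_n=(D+o(1))R_n^d$ elements. With $h_\lambda$ as in (1), define for $E\subset S$
$$
a_n(E)=R_n^{-d}\sum_{\lambda\in\Gamma_n}\int_E|h_\lambda|^2 .
$$

**Claim.** *Suppose that $\#H=m\ge1$ and that the sets $E+\eta$, $\eta\in H$, are disjoint subsets of $\Omega$. Put $K=(S\setminus E)+H$. Then*
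$$
\liminf_{n\to\infty}a_n(E)\ge\frac mB\,(D-|K|)_+ .\tag{3}
$$

The theorem follows from the claim. Taking $E=\varnothing$ and $H=\{0\}$ gives $D\le|S|$. Since the $E_i$ are disjoint, $\sum_ia_n(E_i)\le M^2N_nR_n^{-d}\to M^2D$. Thus (3) and Fatou's lemma give (2).

To prove the claim, we may assume $\kappa:=D-|K|>0$. Fix $0<\varepsilon<\kappa$, take $n$ large, and omit the index $n$.

**Step 1: many polynomials are small on $K$.** Lemma 4 gives orthonormal vectors $c^1,\dots,c^k\in\mathbb C^\Gamma$ with
$$
k\ge N-(|K|+\varepsilon)R^d=(\kappa-\varepsilon+o(1))R^d,\qquad
\sum_{\nu=1}^k\int_K|P_{c^\nu}|^2\le\varepsilon N.\tag{4}
$$

**Step 2: a translation makes them small on $E$ as well.** By disjointness and the Bessel bound,
$$
\sum_{\eta\in H}\sum_\nu\int_{E+\eta}|P_{c^\nu}|^2\le\sum_\nu\int_\Omega|P_{c^\nu}|^2\le Bk.
$$
Choose $\eta\in H$ whose contribution is at most $Bk/m$. Put $b^\nu_\lambda=e_\lambda(\eta)c^\nu_\lambda$. The vectors $b^\nu$ are orthonormal, and $P_{b^\nu}(t)=P_{c^\nu}(t+\eta)$. Since $(S\setminus E)+\eta\subset K$, we get
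$$
\sum_\nu\int_E|P_{b^\nu}|^2\le\frac{Bk}m,\qquad
\sum_\nu\int_{S\setminus E}|P_{b^\nu}|^2\le\varepsilon N.\tag{5}
$$

**Step 3: pairing with the dual system.** Put $g_\nu=\sum_{\lambda\in\Gamma}b^\nu_\lambda h_\lambda$. By (1),
$$
\int_SP_{b^\nu}\overline{g_\nu}=\sum_\lambda|b^\nu_\lambda|^2=1.\tag{6}
$$
Bessel's inequality in $\mathbb C^\Gamma$ gives $\sum_\nu|g_\nu(t)|^2\le\sum_{\lambda\in\Gamma}|h_\lambda(t)|^2$ for almost every $t$. Therefore
$$
\sum_\nu\int_E|g_\nu|^2\le a(E)R^d,\qquad\sum_\nu\int_S|g_\nu|^2\le M^2N.\tag{7}
$$
Sum (6) over $\nu$, split $S$ into $E$ and $S\setminus E$, and apply the Cauchy–Schwarz inequality with (5) and (7). This gives
$$
k\le\Bigl(\frac{Bk}m\Bigr)^{1/2}\bigl(a(E)R^d\bigr)^{1/2}+\sqrt\varepsilon\,MN .
$$
With $x=kR^{-d}$, the inequality reads
$$
\Bigl(\frac{B\,a(E)}m\Bigr)^{1/2}\ge\sqrt x-\frac{\sqrt\varepsilon\,MNR^{-d}}{\sqrt x}.
$$
The right side is increasing in $x$, so (4) yields
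$$
\liminf_{n\to\infty}\Bigl(\frac{B\,a_n(E)}m\Bigr)^{1/2}\ge\sqrt{\kappa-\varepsilon}-\frac{\sqrt\varepsilon\,MD}{\sqrt{\kappa-\varepsilon}}.
$$
Letting $\varepsilon\to0$ proves (3). ∎

## 4. Complete uniformly minimal systems have critical density

Completeness alone does not imply a Landau-type lower density bound. Together with uniform minimality it does, on the interior of $S$. Related results appear in [NO] and [N]. We prove the form we need.

**Lemma 5.** *Let $S\subset\mathbb R^d$ be bounded and let $1\le p\le2$. Suppose $\mathcal E(\Lambda)$ is complete and uniformly minimal in $L^p(S)$. Then $\Lambda$ is $M$-minimal on $S$ for some $M$, and $D^-(\Lambda)\ge|\operatorname{int}S|$.*

*Proof.* Let $q\in[2,\infty]$ be the exponent conjugate to $p$. By the Hahn–Banach theorem there is a biorthogonal system $(h_\lambda)$ bounded in $L^q(S)$. It is also bounded in $L^2(S)$. So (1) holds for some $M$, and $\Lambda$ is separated.

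Let $F\in C_c^\infty(\operatorname{int}S)$ and write $\widehat F(\lambda)=\int F\overline{e_\lambda}$. Then $\sum_\Lambda|\widehat F(\lambda)|<\infty$. The function $F-\sum\widehat F(\lambda)h_\lambda$ belongs to $L^q(S)$ and annihilates $\mathcal E(\Lambda)$, so it vanishes by completeness. Hence
$$
\|F\|_2\le M\sum_{\lambda\in\Lambda}|\widehat F(\lambda)|.\tag{8}
$$

Suppose that $D^-(\Lambda)<|\operatorname{int}S|$. Choose disjoint closed cubes $J_1,\dots,J_n\subset\operatorname{int}S$ with a common side $s$, and $0<\theta<1$, such that $ns^d\theta^d>D^-(\Lambda)$. Choose $\varphi_j\in C_c^\infty(\operatorname{int}S)$ with disjoint supports and $\varphi_j=1$ on $J_j$.

There are cubes $Q$ of side $R\to\infty$ with $\#(\Lambda\cap Q)=(D^-(\Lambda)+o(1))R^d$. Let $Z$ be the set of points of $s^{-1}\mathbb Z^d$ in the concentric cube of side $\theta R$. For large $R$,
$$
n\,\#Z=(ns^d\theta^d+o(1))R^d>\#(\Lambda\cap Q).
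$$
By linear algebra there is a function
$$
F=\sum_{j=1}^n\sum_{k\in Z}c_{jk}\varphi_je_k,\qquad\max|c_{jk}|=1,
$$
with $\widehat F=0$ on $\Lambda\cap Q$. Orthogonality on the cubes $J_j$ gives $\|F\|_2^2\ge s^d$. On the other hand, $\Lambda$ is separated and the $\widehat\varphi_j$ decay rapidly, so
$$
\sum_{\lambda\in\Lambda}|\widehat F(\lambda)|
\le\sum_{j,k}\ \sum_{\substack{\lambda\in\Lambda\\|\lambda-k|\ge(1-\theta)R/2}}|\widehat\varphi_j(\lambda-k)|
=O(R^d\cdot R^{-d-1}).
$$
This contradicts (8) for large $R$. ∎

## 5. Proof of Theorem 1

### A criterion

**Proposition 6.** *Let $S=\bigcup_{i\ge0}F_i\subset\mathbb R^d$ be bounded, and put $S_i=F_0\cup\dots\cup F_i$. Suppose that for every $i\ge1$ we have $|F_i|>0$, and that there is a set $H_i$ of $m_i$ vectors of length at most $1$ such that:*

1. *the sets $F_i+\eta$, $\eta\in H_i$, are disjoint;*
2. *$|F_i\cap S_{i-1}|\le\frac14|F_i|$;*
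3. *$|S_{i-1}+H_i|\le|S_{i-1}|+\frac14|F_i|$;*
4. *$m_i\sum_{k>i}|F_k|\le\frac14|F_i|$.*

*If $\sum_{i\ge1}m_i|F_i|=\infty$, then $S$ has property (i) of Theorem 1. If also $|\operatorname{int}S|=|S|$, then $S$ has property (ii).*

*Proof.* The sets $E_i=F_i\setminus S_{i-1}$ are disjoint, and $S\setminus E_i\subset S_{i-1}\cup\bigcup_{k>i}F_k$. By conditions 3 and 4, the set $K_i=(S\setminus E_i)+H_i$ satisfies $|K_i|\le|S_{i-1}|+\frac12|F_i|$. By condition 2, $|S|\ge|S_{i-1}|+\frac34|F_i|$. Thus
$$
|K_i|\le|S|-\tfrac14|F_i|.\tag{9}
$$

Fix $M$, and let $\Omega$ be the closed $1$-neighbourhood of $S$. By Section 2, all $M$-minimal sets on $S$ have a common Bessel bound $B$ on $\Omega$. Choose $n$ with $\sum_{i=1}^nm_i|F_i|>8BM^2|S|$, and put $\gamma=\frac18\min_{1\le i\le n}|F_i|$.

If an $M$-minimal set had $D=D^+(\Lambda)>|S|-\gamma$, then (9) and Theorem 2 would give
$$
\frac18\sum_{i=1}^nm_i|F_i|\le\sum_im_i(D-|K_i|)_+\le BM^2|S|,
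$$
contrary to the choice of $n$. This proves (i).

If $|\operatorname{int}S|=|S|$, then by Lemma 5 a complete uniformly minimal system in $L^p(S)$ would be $M$-minimal for some $M$, with $D^+(\Lambda)\ge D^-(\Lambda)\ge|S|$. This contradicts (i). ∎

In both constructions we take
$$
m_1=8,\qquad m_{i+1}=8m_i^2,\qquad |F_i|=\frac{\beta}{i\,m_i},
$$
with a constant $\beta>0$. Then $\sum_i1/m_i<1/4$ and $\sum_im_i|F_i|=\infty$. Condition 4 holds because
$$
m_i\sum_{k>i}|F_k|\le m_i\cdot\frac\beta i\cdot\frac2{m_{i+1}}=\frac14|F_i|.
$$
It remains to arrange conditions 1–3.

### The set (A)

Let $F_0=\{0\}$. For positive integers $n_i$, to be chosen inductively, put $\ell_i=1/(i\,n_i)$ and
$$
F_i=\bigcup_{k=1}^{n_i}\Bigl[k\ell_i-\frac{\ell_i}{m_i},\ k\ell_i\Bigr]\subset\Bigl(0,\frac1i\Bigr],\qquad
H_i=\Bigl\{\frac{j\ell_i}{m_i}:0\le j<m_i\Bigr\}.
$$
For any $n_i$ we have $|F_i|=1/(i\,m_i)$, and condition 1 holds. Each tooth lies at the right end of its period, so
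$$
|F_i\cap[0,x]|\le x/m_i\qquad(x>0).\tag{10}
$$

Suppose $n_1,\dots,n_{i-1}$ have been chosen, and let $n_i\to\infty$. The set $S_{i-1}$ consists of finitely many intervals and a point, and $0\in H_i\subset[0,\ell_i]$. Hence $|S_{i-1}+H_i|\to|S_{i-1}|$. Also, using (10),
$$
|F_i\cap S_{i-1}|\longrightarrow\frac{|S_{i-1}\cap[0,1/i]|}{m_i}\le|F_i|\sum_{1\le k<i}\frac1{m_k}<\frac14|F_i|.
$$
So conditions 2 and 3 hold once $n_i$ is large enough.

For $x>0$, only finitely many $F_i$ meet $[x,1]$. By (10), $S$ contains no interval $(0,x)$. Therefore $S$ is compact and has the form (A). Its boundary is countable, so $|\operatorname{int}S|=|S|$. Proposition 6 gives (i) and (ii).

### The domain (B)

Let $\tau_i$ be the continuous $1$-periodic function whose graph over $[0,1/m_i]$ is a symmetric tent of height $1$, and which vanishes on $[1/m_i,1]$. For positive integers $n_i$ put
$$
\psi_i(x)=\frac\varepsilon i\,\tau_i(n_ix),\qquad\psi=\sup_i\psi_i .
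$$
Since $0\le\psi_i\le\varepsilon/i$, the finite maxima converge uniformly to $\psi$. So $\psi$ is continuous, with values in $[0,\varepsilon]$. Let $F_0=(0,1)^d$ and
$$
F_i=\{t\in(0,1)^{d-1}\times\mathbb R:\ 1\le t_d<1+\psi_i(t_1)\},\qquad
H_i=\Bigl\{\Bigl(\frac j{n_im_i},0,\dots,0\Bigr):0\le j<m_i\Bigr\}.
$$
Then $S=\bigcup F_i$ is exactly the open set in (B), and $|F_i|=\varepsilon/(2i\,m_i)$. The sets $F_i+\eta$ have disjoint projections onto the first axis, so condition 1 holds.

Fix $n_1,\dots,n_{i-1}$ and let $n_i\to\infty$. The bounded set $S_{i-1}$ has null boundary, so $|S_{i-1}+H_i|\to|S_{i-1}|$. The set
$$
A=\{x\in(0,1):\psi_k(x)>0\text{ for some }k<i\}
$$
is a finite union of intervals with $|A|<1/4$, and
$$
|F_i\cap S_{i-1}|\le\int_A\psi_i\longrightarrow|A|\,|F_i|<\tfrac14|F_i|.
$$
Conditions 2 and 3 therefore hold for large $n_i$. Since $S$ is open, Proposition 6 gives (i) and (ii). This completes the proof of Theorem 1. ∎

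## 6. Proof of Theorem 3

### Part (a)

We use the classical device of maximizing a determinant, followed by a Kolmogorov-width count of the kind used in [OU]. Put $\theta=|S|-M^{-2}$. If $\theta\le0$ we can take $\Lambda=\varnothing$, so assume $\theta>0$.

For a finite $\Gamma\subset\mathbb Z$, let $V_\Gamma$ be the span of $\mathcal E(\Gamma)$ in $L^2(S)$. Let $G(\Gamma)$ be the Gram determinant of $\mathcal E(\Gamma)$, with $G(\varnothing)=1$. For $n\notin\Gamma$ we have
$$
G(\Gamma\cup\{n\})=G(\Gamma)\operatorname{dist}(e_n,V_\Gamma)^2.
$$
Choose $\Gamma=\Gamma_N\subset\{1,\dots,N\}$ maximizing $M^{2\#\Gamma}G(\Gamma)$. The maximum is at least $1$, so $G(\Gamma)>0$. Comparison with the sets $\Gamma\setminus\{n\}$ shows that $\Gamma$ is $M$-minimal. Comparison with the sets $\Gamma\cup\{n\}$ shows that $\operatorname{dist}(e_n,V_\Gamma)\le1/M$ for all $1\le n\le N$.

Let $(v_j)$ be an orthonormal basis of $V_\Gamma$. Bessel's inequality in $L^2[0,1]$ gives
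$$
N|S|=\sum_j\sum_{n=1}^N|\langle e_n,v_j\rangle|^2+\sum_{n=1}^N\operatorname{dist}(e_n,V_\Gamma)^2\le\#\Gamma+NM^{-2}.
$$
Thus $\#\Gamma_N\ge\theta N$.

To pass to an infinite set, take $N>\theta^{-2}$ and put
$$
u(k)=\#(\Gamma_N\cap[1,k])-(\theta-N^{-1/2})k\qquad(k=0,\dots,N).
$$
Then $u(0)=0$, $u(N)\ge\sqrt N$ and $u(k+1)-u(k)\le1$. If $u$ attains its minimum at $a_N$, it follows that $N-a_N\ge\sqrt N$ and
$$
\#\bigl((\Gamma_N-a_N)\cap[1,k]\bigr)\ge(\theta-N^{-1/2})k\qquad(1\le k\le\sqrt N).
$$
Along a subsequence, the indicators of $\Gamma_N-a_N$ converge pointwise to the indicator of a set $\Lambda\subset\mathbb Z$. This set satisfies $\#(\Lambda\cap[1,k])\ge\theta k$ for every integer $k\ge1$, so $D^+(\Lambda)\ge\theta$. Every finite subset of $\Lambda$ lies in a translate of some $\Gamma_N$. Hence $\Lambda$ is $M$-minimal.

### Parts (b) and (c)

Let $B\ge1$. Put $w=\lfloor8BM^2\rfloor+1\le9BM^2$ and $b=20w$. For $1\le i\le w$ let
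$$
A_i=\{t\in[0,1):\ b^it\bmod1\in[0,1/w)\},\qquad S=\bigcup_{i=1}^wA_i,
$$
$$
E_i=A_i\setminus\bigcup_{k\ne i}A_k,\qquad H_i=\Bigl\{\frac j{wb^i}:0\le j<w\Bigr\}.
$$
Membership in $A_i$ means that the $(i+1)$-st base-$b$ digit of $t$ is less than $20$. So the $A_i$ are independent, and
$$
|S|=1-\Bigl(1-\frac1w\Bigr)^w>\frac12,\qquad
|E_i|=\frac1w\Bigl(1-\frac1w\Bigr)^{w-1}\ge\frac1{\mathrm e\,w}.
$$
The sets $A_i+\eta$, $\eta\in H_i$, partition $\Omega=[0,1)$.

We estimate $K_i=(S\setminus E_i)+H_i=\bigcup_{k\ne i}(A_k+H_i)$.

- For $k>i$ we have $b^kH_i\subset\mathbb Z$, so $A_k+H_i\subset A_k\cup[1,1+b^{-i})$.
- For $k<i$, the set $A_k$ consists of $b^k$ intervals, and adding $H_i$ enlarges each by at most $b^{-i}$.

Therefore
$$
|K_i|\le|S|-|E_i|+\sum_{k=0}^{i-1}b^{k-i}\le|S|-\frac1{\mathrm e\,w}+\frac1{10w}\le|S|-\frac1{4w}.
$$

Let $\Lambda$ be $M$-minimal on $S$, with Bessel bound $B$ on $[0,1)$. If $D^+(\Lambda)\ge|S|-1/(8w)$, then Theorem 2 gives $w\cdot w/(8w)\le BM^2$, contrary to the choice of $w$. Hence
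$$
D^+(\Lambda)<|S|-\frac1{8w}\le|S|-\frac1{72BM^2}.\tag{11}
$$
Every $\Lambda\subset\mathbb Z$ has Bessel bound $B=1$ on $[0,1)$. This proves (b).

For (c), let $\Lambda\subset\mathbb R$ be $M$-minimal on an arbitrary $S\subset[0,1]$, and fix $\lambda\in\Lambda$. The entire function $f(z)=\int_Se^{2\pi izt}\overline{h_\lambda(t)}\,dt$ satisfies
$$
f(\lambda)=1,\qquad f=0\text{ on }\Lambda\setminus\{\lambda\},\qquad|f(z)|\le Me^{2\pi|\operatorname{Im}z|}.
$$
Jensen's formula on the disc $|z-\lambda|\le\mathrm e$ shows that $f$ has at most $\log M+2\pi\mathrm e$ zeros in $|z-\lambda|\le1$. So every unit interval contains $O(1+\log M)$ points of $\Lambda$, and $\Lambda$ is a union of $O(1+\log M)$ sets that are $1$-separated.

Each of these sets has an absolute Bessel bound on $[0,1)$. By the Cauchy–Schwarz inequality, $\Lambda$ has Bessel bound $B=C(1+\log M)$, with an absolute $C\ge1$ that does not depend on $S$. Using this $B$ in the construction above, (11) gives (c). ∎

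## 7. What remains open

Theorem 1 does not decide whether the disc or the triangle has an exponential Schauder basis. Our argument also does not cover $L^p(S)$ for $p>2$, where the dual system need not be bounded in $L^2$. Finally, it does not exclude complete minimal systems whose dual norms are unbounded.
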